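# Exact Branching Probabilities and Few-Wave Exponents of the Two-Dimensional Sandpile Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two problems raised by the real space renormalization of the sandpile model are treated rigorously. In a single large avalanche, the branching frequencies of the topplings are shown to converge to the degree probabilities of the uniform spanning tree, which proves a precise form of Ivashkevich's hypothesis. The area covered by the last $k$ waves is shown to have exponent $\tau=11/8$ for every fixed $k$, and for every $k$ growing more slowly than the logarithm of the area. The exponent of the complete avalanche is not determined.

---

A slowly driven system may settle, without any tuning, into a state in which its response has no characteristic size [1]. The best understood example is the Abelian sandpile [2]. Each site of the square lattice has a height $z\in\{1,2,3,4\}$. A site whose height exceeds 4 topples and gives one particle to each neighbor. Let $\nu$ be the stationary state of the infinite lattice [3], and add a particle at the origin $o$. The resulting avalanche is almost surely finite [4].

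The avalanche can be arranged in waves [5]. One topples $o$ once, relaxes all other sites, and repeats this while $o$ is unstable. No site topples twice in a wave. The *area* of a set is its number of sites, and its *radius* is its largest distance from $o$.

The renormalization group (RG) of Pietronero *et al.* [6], as refined by Ivashkevich [7], describes a coarse grained avalanche by four branching probabilities. Its fixed point gives the area distribution $P(a)\sim a^{-\tau}$ with $\tau=1.248$, close to the proposed value $5/4$ [8]. Ivashkevich noticed that the fixed point is also close to the degree probabilities of the uniform spanning tree [9],

$$
\begin{aligned}
p_1&=\frac8{\pi^2}-\frac{16}{\pi^3}, & p_2&=\frac8\pi-\frac{36}{\pi^2}+\frac{48}{\pi^3},\\
p_3&=2-\frac{16}\pi+\frac{48}{\pi^2}-\frac{48}{\pi^3}, & p_4&=-1+\frac8\pi-\frac{20}{\pi^2}+\frac{16}{\pi^3}.
\end{aligned}\tag{1}
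$$

He put forward the hypothesis that these are the branching probabilities of the toppling process.

Much less has been proved. Bhupatiraju, Hanson and Járai [10] showed that the area exceeds $t$ with probability at least $t^{-3/8+o(1)}$, the value predicted for the last wave in [5]. They also bounded the radius tail of the last $k$ waves by $C_kr^{-\alpha_k}$, with a decreasing sequence of positive exponents $\alpha_k$. Bou-Rabee [4] bounded the radius tail of the whole avalanche by a negative power of $\log r$. The exact exponents are open [11].

This Letter proves the hypothesis and shows that every $\alpha_k$ can be taken arbitrarily close to the optimal value $3/4$. To give the hypothesis a precise meaning, update each wave in parallel, and order simultaneously arriving particles by a fixed convention. The *parent* of a toppling is the toppling whose particle raised the height to 5. The *branching number* of a toppling is one plus the number of its children. Let $a$ be the area of the avalanche, and let $f_i$ be the fraction of all its topplings, in all waves, that have branching number $i$.

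**Theorem 1.** *For every $M$, as $t\to\infty$,*

$$
\nu\Big(\max_{1\le i\le4}|f_i-p_i|>t^{-1/50}\ \Big|\ a\ge t\Big)=O(t^{-M}).\tag{2}
$$

*For every $\varepsilon>0$, the same bound holds for the event that the area is smaller than the radius to the power $2-\varepsilon$.*

Let $r_k$ and $a_k$ be the radius and area of the union of the last $k$ waves, or of all waves if there are fewer than $k$.

**Theorem 2.** *For every $\varepsilon>0$ there is a constant $C$ such that, for all $k,r,t\ge1$,*

$$
\nu(r_k>r)\le C^k r^{-3/4+\varepsilon},\qquad \nu(a_k>t)\le C^k t^{-3/8+\varepsilon}.\tag{3}
$$

*If $k=o(\log r)$, respectively $k=o(\log t)$, then*

$$
\nu(r_k>r)=r^{-3/4+o(1)},\qquad \nu(a_k>t)=t^{-3/8+o(1)}.\tag{4}
$$

These results fall short of determining $\tau$ for avalanches with an unrestricted number of waves. They neither prove nor disprove the value $5/4$ for that exponent.

We first collect the known facts that we use. Let $T$ be the uniform spanning tree of the lattice, with law $\mathbb P$. It has one end, and its planar dual is again a uniform spanning tree [12]. The path from a site to infinity is its *ray*. The *past* $\mathcal P(y)$ is the finite set of sites whose rays contain $y$. We write $B_n$ for the disc of radius $n$ about $o$. An event depending on a scale $R$ is *overwhelming* if its complement has probability $O(R^{-M})$ for every $M$.

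(a) The expected number of steps that the ray from $o$ takes to leave $B_R$ is $R^{5/4+o(1)}$ [13,14]. For each $\varepsilon>0$, the stretched exponential bounds of Barlow and Masson [14,15] and a union bound make the following events overwhelming:

- The ray from $o$ leaves $B_{2R}$ within $R^{5/4+\varepsilon}$ steps.
- Every path of $T$ or of its dual that lies in $B_{3R}$ and has diameter at least $R/10$ has at least $R^{5/4-\varepsilon}$ steps.
- Every site of $B_{3R}$ has at least $R^{2-2\varepsilon}$ sites within tree distance $\frac12R^{5/4-\varepsilon}$.

(b) Run a loop-erased walk from $o$ to the boundary of $B_n$, and keep its part after the last visit to $B_m$. An independent simple random walk from $o$, stopped on leaving $B_n$, avoids this part with probability at most $C_s(m/n)^s$, for every $s<3/4$ [14,16].

(c) Consider the uniform spanning tree of the lattice, or of any finite connected subset containing $B_{n+1}$. Its edges inside $B_n$ stochastically dominate those of the tree of $B_n$ with wired boundary. Moreover, the edges of $T$ are negatively associated [12].

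(d) If a function of $m$ edge indicators of $T$ changes by at most 1 when one indicator changes, it deviates from its mean by more than $u\le m$ with probability at most $Ce^{-cu^2/m}$ [17].

(e) On a finite graph with a sink, burning from the sink is a bijection between recurrent configurations and spanning trees [18]. Suppose some sites are held unburnt and the configuration is uniform. Then the burnt set has the law of the set of sites whose paths to the sink, in a uniform spanning tree, avoid the held sites [4,19].

We need (b) for all sites of a disc at once. Let $\pi(\ell,n)$ be the probability, in the wired tree of $B_n$, that some site of $B_\ell$ is not joined to $o$ by tree edges inside $B_n$. We claim that for every $s<3/4$ and $1\le\ell\le n$,

$$
\pi(\ell,n)\le C_s(\ell/n)^s.\tag{5}
$$

We may assume that $n/\ell$ is large. Use Wilson's algorithm [12], starting from $o$. A site $x\in B_{2\ell}$ fails to be joined to $o$ only if a walk from $x$ leaves $B_n$ without meeting the first branch. Apply (b) with $m=8\ell$, and use Harnack's inequality to move the starting point from $x$ to $o$. The failure probability is then at most $C(\ell/n)^{s'}$ for any $s'<3/4$. The possibility that the two paths meet only at their exit point adds $O(1/n)$, which is smaller.

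Now use successively finer grids, as in [20]. Put $\delta=(\ell/n)^\gamma$ with a small $\gamma>0$. Let $2^J$ be the largest power of two not exceeding $\max(1,\delta\ell)$. For $0\le j\le J$, level $j$ consists of the points of the grid of spacing $2^{J-j}$ in the disc of radius $\ell(1+2^{-j/2})$. It has at most $C\delta^{-2}4^j$ points, and level $J$ contains all of $B_\ell$. Run the algorithm level by level. Some point of level 0 fails with probability at most $C\delta^{-2}(\ell/n)^{s'}$.

Suppose no point has failed so far, and start a walk from a point of level $j+1$. To leave the disc of level $j$, it must travel a distance of at least $c\ell2^{-j/2}$. Along the way it is always within $C2^{J-j}$ of a branch leading to the boundary. Each time it moves a fixed multiple of this distance, it has a probability bounded away from zero of encircling a point of that branch, and hence of hitting it. It therefore fails with probability at most $C\exp(-c2^{j/2}/\delta)$. Summing over points and levels gives

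$$
\pi(\ell,n)\le C\delta^{-2}(\ell/n)^{s'}+Ce^{-c/\delta}.
$$

Choosing $s'-2\gamma\ge s$ proves (5).

We next express waves through $T$. In a finite box, consider all pairs consisting of a recurrent configuration and one wave of its avalanche. The heights away from $o$ at the start of that wave run exactly once through the recurrent configurations of the box with $o$ as a second sink [5,10]. The wave occupies a given connected set $A\ni o$ exactly when two conditions hold:

- The reduced heights $\zeta(x)=z(x)-4+\deg_A(x)$ on $A\setminus\{o\}$ are recurrent for the graph $A$ with sink $o$.
- The heights outside $A$ are recurrent for the box with $A$ and its incident edges deleted.

The tree $\theta$ formed by the parent relation is the burning tree of $\zeta$. Thus the expected number of waves with given $A$ and $\theta$ is the number of spanning trees of the box without $A$, divided by the number of spanning trees of the box.

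Let the box grow, and call the limit of this ratio $w(A)$. For every spanning tree $\theta$ of $A$ and every edge $e$ from a site $y\in A$ to the outside,

$$
w(A)=\mathbb P\big(\mathcal P(y)=A,\ T|_A=\theta,\ \text{the ray from }y\text{ starts with }e\big).\tag{6}
$$

Any specified finite sequence of waves depends on finitely many heights. By Fatou's lemma, the $\nu$-expected number of waves with given $(A,\theta)$ is therefore at most $w(A)$.

Fix $R$, and consider sets $A$ of radius in $(R,2R]$. Let $b(A)\ge1$ be the number of edges leaving $A$ from sites outside $B_{R/2}$. Averaging (6) over these edges gives, for any $g\ge0$,

$$
\sum_{A,\theta}w(A)\,g(A,\theta)=\mathbb E\sum_{y}\frac{g\big(\mathcal P(y),T|_{\mathcal P(y)}\big)}{b(\mathcal P(y))}.\tag{7}
$$

On the right, $y$ runs over the sites of the ray from $o$ that lie outside $B_{R/2}$ and whose past has radius in $(R,2R]$. There are at most $CR^2$ such sites. For bounded $g$, the complement of an overwhelming event thus contributes only $O(R^{-M})$ to (7).

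On the overwhelming event in (a), three estimates hold.

First, there are at most $R^{5/4+\varepsilon}$ terms, since the path from $o$ to $y$ lies in $\mathcal P(y)\subset B_{2R}$.

Second, the boundary of $\mathcal P(y)$ is a dual cycle that surrounds $o$ and reaches distance $R$. All its edges but one belong to the dual tree. It contains a dual tree path of diameter at least $R/10$ that stays outside $B_{R/2+1}$, so $b(\mathcal P(y))\ge R^{5/4-\varepsilon}$.

Third, $\mathcal P(y)$ contains a site at distance at least $R/2$ from $y$. The tree ball of radius $\frac12R^{5/4-\varepsilon}$ about that site does not reach $y$, so it lies in $\mathcal P(y)$.

Together these give

$$
\sum_y\frac1{b(\mathcal P(y))}\le R^{2\varepsilon},\qquad |\mathcal P(y)|\ge R^{2-2\varepsilon}.\tag{8}
$$

We can now prove Theorem 2. The idea that a wave repeats the preceding one up to its boundary is due to [8], and Bou-Rabee [4] used it for one pair of consecutive waves. Here we iterate it as a Markov chain.

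Call a site of a set *interior* if all four of its neighbors belong to the set. Let $\rho(D)$ be the distance from $o$ to the nearest site outside $D$. Given a wave with support $A$ and initial heights $z$, put $D_0=A$. If $o$ is interior to $D_i$, let $D_{i+1}$ be the set that topples, starting from the heights $z$, when $o$ topples once and only interior sites of $D_i$ may follow. Otherwise put $D_{i+1}=D_i$.

Suppose that $o$ is interior to $D_0,\dots,D_{i-1}$. Then the $i$th subsequent wave exists and contains $D_i$. Indeed, by induction, the given wave and the next $i-1$ waves all contain $D_{i-1}$. The heights at its interior sites, including $o$, have therefore returned to $z$. So $o$ topples again, and the topplings defining $D_i$ can be repeated. In particular, if the given wave is one of the last $k$, then

$$
\rho(D_{k-1})=1.\tag{9}
$$

Under the weights $w$, the reduced heights on $D_0$ are uniform over its recurrent configurations. This property passes from $D_i$ to $D_{i+1}$. To see it, fix a possible value $D'$ of $D_{i+1}$. A recurrent configuration of $D_i$ produces $D'$ exactly when two conditions hold:

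- Its reduced heights on $D'$ are recurrent for $D'$.
- After $D'$ has burnt, no further interior site can burn, but the rest of $D_i$ burns once the non-interior sites are released.

The second condition involves only heights outside $D'$. Hence, given $D_0,\dots,D_{i+1}$, the reduced heights on $D_{i+1}$ are uniform.

By (e), $D_{i+1}$ is therefore distributed as the set of sites whose paths to $o$, in a uniform spanning tree of $D_i$, use only interior sites. All sites within distance $\rho(D_i)-2$ of $o$ are interior. So $\rho(D_{i+1})\le\ell$ requires that some site of $B_\ell$ is not joined to $o$ inside $B_{\rho(D_i)-2}$. This is a decreasing event, and (c) and (5) give

$$
\operatorname{Prob}\big(\rho(D_{i+1})\le\ell\mid D_0,\dots,D_i\big)\le C\big(\ell/\rho(D_i)\big)^{s'}.
$$

Take $0<s<s'<3/4$ and sum over dyadic $\ell$. The result is

$$
\mathbb E\big[\rho(D_{i+1})^{-s}\mid D_0,\dots,D_i\big]\le C\rho(D_i)^{-s},\tag{10}
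$$

where $C\ge1$ depends on neither the domain nor $i$. Given $A$, the event (9) thus has probability at most $C^{k-1}\rho(A)^{-s}$, and

$$
\nu(r_k>r)\le C^{k-1}\sum_{A,\theta:\ \operatorname{rad}A>r}w(A)\,\rho(A)^{-s}.\tag{11}
$$

To estimate the sum, restrict it to radii in $(R,2R]$ and use (7). Let $\ell_*$ be the distance from $o$ to the nearest site not joined to $o$ by $T$ inside $B_{R/2}$. The path from $o$ to any site outside $\mathcal P(y)$ passes through $y$, which lies outside $B_{R/2}$. Hence $\rho(\mathcal P(y))\ge\ell_*$. By (c) and (5), $\mathbb E\,\ell_*^{-s}\le CR^{-s}$. With (8), the restricted sum is at most $CR^{-s+2\varepsilon}$.

Summing over $R=r,2r,4r,\dots$ proves the first bound in (3), since $s<3/4$ and $\varepsilon>0$ are arbitrary. The second bound follows because $a_k>t$ implies $r_k\ge c\sqrt t$.

The matching lower bounds come from the last wave alone and are essentially those of [10]. We include the short argument. A wave is the last one exactly when it misses a neighbor of $o$. By Fatou's lemma, the weights $w(A)$ of all such pairs $(A,\theta)$ sum to at most $\nu(z(o)=4)$. The $\nu$-probabilities that these pairs form the last wave sum to exactly $\nu(z(o)=4)$, since avalanches are finite. Each probability is at most $w(A)$, so each equals $w(A)$. Taking $y=o$ in (6), we see that the laws of the last wave and of $\mathcal P(o)$ agree within a factor of 4.

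By translation invariance, $\mathbb E|\mathcal P(o)\cap B_n|$ is the expected number of sites of the ray from $o$ in $B_n$. So (a) and the case $k=1$ of (3) give, for large $n$,

$$
n^{5/4-\varepsilon}\le\mathbb E|\mathcal P(o)\cap B_n|\le Cr^{5/4+\varepsilon}+Cn^2\,\nu(r_1>r).
$$

The choice $n=r^{1+2\varepsilon}$, with $\varepsilon$ small, yields $\nu(r_1>r)\ge r^{-3/4+o(1)}$. By (7) and (8), the probability that some wave has radius above $r$ and area below $r^{2-3\varepsilon}$ is $O(r^{-M})$. Hence $\nu(a_1>t)\ge t^{-3/8+o(1)}$. Since $r_k\ge r_1$ and $a_k\ge a_1$, this proves (4).

We turn to Theorem 1. The difficulty is that the shape of a wave is selected by the tree itself, and that conditioning on a large area distorts the law of its waves. We therefore control all pasts at once, with an error small enough to survive the conditioning.

Tile the lattice by squares of side $m=\lceil R^{1/4}\rceil$. The number of sites of degree $i$ in a square has mean $p_im^2$, and changes by at most 2 when one edge changes. By (d), it is overwhelming that this number is within $m^{3/2}$ of its mean in every square meeting $B_{2R}$.

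Choose a central site in each square. Call the square *bad* if one of its sites is not joined to the central site inside the disc of radius $m^2$ about it. By (c) and (5) with $s=1/2$, this has probability at most $Cm^{-1/2}$. Divide the squares meeting $B_{2R}$ into $O(m^2)$ classes, each with $O(R)$ members whose discs are disjoint. Badness is a decreasing event, so negative association gives the Chernoff bound within each class. It is thus overwhelming that the bad squares meeting $B_{2R}$ contain at most $CR^2m^{-1/2}$ sites.

Consider a past $A=\mathcal P(y)\subset B_{2R}$. A tree path from $A$ to its complement passes through $y$. Hence a square meeting both $A$ and its complement is either bad or has $y$ in its disc. Such squares contain at most

$$
CR^2m^{-1/2}+Cm^4\le CR^{15/8}
$$

sites. All other sites of $A$ lie in squares contained in $A$, whose total counting error is also at most $CR^{15/8}$. The branching number of a site in the wave $(A,T|_A)$ equals its degree in $T$, except possibly at $o$ and $y$.

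Write $n_i(A,\theta)$ for the number of topplings in a wave with branching number $i$. Using (8) with $\varepsilon\le1/200$, we find on an overwhelming event that every past in (7) satisfies

$$
|A|\ge R^{2-2\varepsilon},\qquad \big|n_i(A,\theta)-p_i|A|\big|\le R^{-1/9}|A|.\tag{12}
$$

Apply (7) to the indicator that (12) fails, and sum over $R=t^{1/5},2t^{1/5},\dots$. Outside an event of $\nu$-probability $O(t^{-M})$, every wave of radius above $t^{1/5}$ satisfies (12) at its own scale.

Suppose that this holds and that $a\ge t$. The radius $r$ of the avalanche is at least $c\sqrt t$, and the wave attaining it gives $a\ge cr^{2-2\varepsilon}$. An avalanche of radius $r$ has at most $r+1$ waves [10]. The waves of radius at most $t^{1/5}$ therefore contain at most

$$
Crt^{2/5}\le Cr^{9/5}
$$

topplings, which is a fraction $O(t^{-1/12})$ of the total. In each remaining wave the frequencies are within $t^{-1/45}$ of (1). Thus $|f_i-p_i|\le t^{-1/50}$ for large $t$. Dividing the exceptional probability by $\nu(a\ge t)\ge t^{-3/8+o(1)}$ proves both assertions of Theorem 1.

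The results are compared with the RG fixed point in Table I.

**Table I.** Fixed point values of Ref. [7] and the values proved here.

| | $p_1$ | $p_2$ | $p_3$ | $p_4$ |
|---|---|---|---|---|
| RG | 0.295 | 0.435 | 0.229 | 0.041 |
| Theorem 1 | 0.2945 | 0.4470 | 0.2224 | 0.0361 |

| | $\tau$ |
|---|---|
| RG, whole avalanche | 1.248 |
| Theorem 2, last $k=o(\log a)$ waves | $11/8$ |

Theorem 1 concerns the branching of actual topplings, for which the coarse grained probabilities of [7] are an approximation. It also proves that large avalanches have dimension two, which the RG assumes when it converts a distribution of radii into $\tau$.

Theorem 2 restricts the way in which the RG exponent could arise. An avalanche with at most $k$ waves coincides with its last $k$ waves. By (3), there is a constant $c>0$ such that

$$
\nu\big(a>t\ \text{and there are at most } c\log t\text{ waves}\big)=O(t^{-5/16}).\tag{13}
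$$

This is negligible compared with the tail $t^{-1/4}$ that corresponds to $\tau=5/4$. If that value is correct, almost all large avalanches must have at least $c\log t$ waves. It cannot be obtained from avalanches with a bounded number of topplings per site.

---

[1] P. Bak, C. Tang and K. Wiesenfeld, Phys. Rev. Lett. **59**, 381 (1987).

[2] D. Dhar, Phys. Rev. Lett. **64**, 1613 (1990).

[3] S. R. Athreya and A. A. Járai, Commun. Math. Phys. **249**, 197 (2004); erratum, **264**, 843 (2006).

[4] A. Bou-Rabee, *Sandpile avalanches in two dimensions are finite*, arXiv:2610.13940.

[5] E. V. Ivashkevich, D. V. Ktitarev and V. B. Priezzhev, Physica A **209**, 347 (1994).

[6] L. Pietronero, A. Vespignani and S. Zapperi, Phys. Rev. Lett. **72**, 1690 (1994).

[7] E. V. Ivashkevich, Phys. Rev. Lett. **76**, 3368 (1996).

[8] V. B. Priezzhev, D. V. Ktitarev and E. V. Ivashkevich, Phys. Rev. Lett. **76**, 2093 (1996).

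[9] S. S. Manna, D. Dhar and S. N. Majumdar, Phys. Rev. A **46**, R4471 (1992).

[10] S. Bhupatiraju, J. Hanson and A. A. Járai, Electron. J. Probab. **22**, no. 85 (2017).

[11] X. Li, R. Liu and D. Shiraishi, *Tail exponents of the three-dimensional uniform spanning tree and Abelian sandpile*, arXiv:2605.19419.

[12] R. Lyons and Y. Peres, *Probability on Trees and Networks* (Cambridge University Press, 2016), Chs. 4 and 10.

[13] R. Kenyon, Acta Math. **185**, 239 (2000).

[14] M. T. Barlow and R. Masson, Ann. Probab. **38**, 2379 (2010).

[15] M. T. Barlow and R. Masson, Commun. Math. Phys. **305**, 23 (2011).

[16] R. Masson, Electron. J. Probab. **14**, 1012 (2009).

[17] R. Pemantle and Y. Peres, Combin. Probab. Comput. **23**, 140 (2014).

[18] S. N. Majumdar and D. Dhar, Physica A **185**, 129 (1992).

[19] A. A. Járai and N. Werning, J. Theoret. Probab. **27**, 153 (2014).

[20] O. Schramm, Israel J. Math. **118**, 221 (2000).
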